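# The algebras of operators on the classical Banach spaces have infinite homological bidimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helemskii asked whether the Banach algebra $\mathcal B(H)$ of operators on an infinite-dimensional Hilbert space has homological bidimension at least two. Laustsen and Skillicorn proved this bound with $H$ replaced by a Banach space constructed by Read. We prove that the bidimension of $\mathcal B(H)$ is infinite. The same holds for $\mathcal B(E)$ when $E$ is an infinite-dimensional $L_p$-space ($1\le p\le\infty$), $c_0$, or $C(K)$ with $K$ infinite, compact and metrizable. We also show that an extension of some $\mathcal B(E)$ which splits algebraically but not strongly can have one-dimensional kernel.

## 1. Introduction

Scalars are complex. For a Banach algebra $A$, let $A_+$ be the algebra obtained by adjoining an identity. The *homological bidimension* $\operatorname{db}A$ is the supremum of those $n$ for which the continuous Hochschild cohomology group $\mathcal H^n(A,Y)$ is non-zero for some Banach $A$-bimodule $Y$. The *global dimension* $\operatorname{dg}A$ is the supremum of the projective dimensions $\operatorname{dh}_AX$ of left Banach $A$-modules. Both $\operatorname{dg}A$ and $\operatorname{dg}A^{\rm op}$ are at most $\operatorname{db}A$.

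An extension of $A$ is given by a bounded homomorphism from a Banach algebra onto $A$. It is *singular* if the kernel has zero product, and *admissible* if the kernel is complemented. It *splits algebraically* if the homomorphism has a right inverse which is a homomorphism, and *splits strongly* if that right inverse can be chosen bounded.

### Previous results

Laustsen and Skillicorn [LS] proved two theorems about Read's space $E_R$:

1. $\mathcal B(E_R)$ has a singular extension which splits algebraically but not strongly.
2. $\operatorname{db}\mathcal B(E_R)\ge2$.

Kania, Laustsen and Skillicorn [KLS] improved the first theorem by making the extension admissible. In both papers the kernel is infinite-dimensional.

The second theorem is proved by pulling back cohomology from a commutative quotient of $\mathcal B(E_R)$. This method can also give classes of higher degree, but it needs a specially constructed space. Whether $\operatorname{db}\mathcal B(H)\ge2$ is Problem 21 in Helemskii's list [He2]; see also [BDL, p. 27] and [LS]. To my knowledge it has remained open.

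Related lower bounds are known for other algebras. Helemskii proved $\operatorname{dg}A\ge2$ for commutative Banach algebras with infinite spectrum (see [He1]). Aristov [Ar] proved the same bound for infinite-dimensional separable C\*-algebras that are non-unital or of type I. Moran [Mo] found non-metrizable compact spaces $K$ with $\operatorname{dg}C(K)=\infty$.

### New results

A Banach space $E$ has the *uniform approximation property* (UAP) if there are $\lambda\ge1$ and a function $m:\mathbb N\to\mathbb N$ with the following property: any $k$ vectors of $E$ are fixed by some operator on $E$ of norm at most $\lambda$ and rank at most $m(k)$. All $L_p$-spaces have the UAP [PR].

**Theorem A.** *Let $E$ be an infinite-dimensional Banach space satisfying one of the following conditions.*

*(i) $E$ is superreflexive, has the UAP, and has an infinite-dimensional complemented subspace with an unconditional basis.*

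*(ii) $E$ is an $\mathcal L_1$-space.*

*(iii) $E$ is an $\mathcal L_\infty$-space containing a complemented copy of $c_0$ or $\ell_\infty$.*

*Then $\operatorname{db}\mathcal B(E)=\infty$, and there is a Banach $\mathcal B(E)$-bimodule $Y$ with $\mathcal H^n(\mathcal B(E),Y)\ne0$ for every $n\ge1$. Moreover, $\operatorname{dg}\mathcal B(E)=\infty$ in cases (i) and (iii), and $\operatorname{dg}\mathcal B(E)^{\rm op}=\infty$ in cases (i) and (ii).*

This covers all the spaces named in the abstract, and in particular solves Helemskii's problem. We make no claim about arbitrary infinite-dimensional $E$.

Theorem A follows from a result about general Banach algebras. Let $s$ denote the shift $\delta_k\mapsto\delta_{k+1}$ on $\ell_1(\mathbb Z)$.

**Theorem B.** *Let $A$ be a Banach algebra, and let $u\in A_+$ be invertible with $\sup_{n\in\mathbb Z}\|u^n\|<\infty$. Let $E$ be a right Banach $A$-module, and put $Ux=xu$ for $x\in E$. Suppose that one of the following holds.*

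*(a) $E$ is superreflexive and has the UAP, and $U$ has uncountable spectrum.*

*(b) $E$ is isomorphic to a complemented subspace of an $L_1$-space, and there are operators $j:\ell_1(\mathbb Z)\to E$ and $r:E\to\ell_1(\mathbb Z)$ with $rj=\mathrm{id}$, $Uj=js$ and $rU=sr$.*

*Then some left Banach $A$-module has infinite projective dimension. Hence $\operatorname{dg}A=\operatorname{db}A=\infty$.*

**Corollary C.** *We have $\operatorname{dg}A=\operatorname{db}A=\infty$ for every C\*-algebra $A$ containing a self-adjoint element with uncountable spectrum. This includes $C[0,1]$, the Calkin algebra and all infinite-dimensional von Neumann algebras. The same conclusion holds for the convolution algebra $\ell_1(\mathbb Z)$.*

Our last result sharpens the splitting theorems of [LS] and [KLS] to the smallest possible kernel. It is independent of the others, and is a short application of a theorem of Motakis and Pelczar-Barwacz [MP].

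**Theorem D.** *There is a separable Banach space $E$ such that $\mathcal B(E)$ has a singular, admissible extension with one-dimensional kernel which splits algebraically but not strongly.*

### Method

We construct a right $A$-module $L$ with an action of $\mathbb Z$ that commutes with $A$. We then find a cohomology theory for $\mathbb Z$-modules which vanishes on $L\hat\otimes W$ for every Banach space $W$, in all degrees including zero. Tensoring a finite projective resolution of $L^*$ with $L$ would give a finite complex of modules on which this theory vanishes. A trace shows that this is impossible.

Lemma 1 below combines Lindenstrauss's lifting principle [Li] with Johnson's averaging argument [Jo]. For related arguments with non-admissible resolutions, see the work on homological dimensions of Banach spaces in [Wo] and [CCG].

## 2. Conventions

Operators and module maps are bounded. Module actions are bounded, and can be made contractive by renorming. "Exact" means exact as a sequence of vector spaces, and $\hat\otimes$ is the projective tensor product. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

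We use the following facts from [He1, Chapters II and III].

- A left Banach $A$-module is projective exactly when it is a module retract of some $A_+\hat\otimes W$. For a right module $L$, we have $L\hat\otimes_A(A_+\hat\otimes W)=L\hat\otimes W$.
- $\operatorname{dh}_AX$ is the least length of an admissible (that is, linearly split) projective resolution of $X$. Between any two such resolutions there is a chain map covering $\mathrm{id}_X$.
- For $n\ge1$, we have $\operatorname{dh}_AX<n$ exactly when $\operatorname{Ext}^n_A(X,X')=\mathcal H^n(A,\mathcal B(X,X'))$ vanishes for all left modules $X'$.

We also use two facts about the approximation property (AP) and the Radon–Nikodým property (RNP); see [Ry, Chapters 4 and 5].

- If $L$ has the AP, then the maps $\mathrm{id}\otimes\psi:L\hat\otimes W\to L$, for $\psi\in W^*$, separate points.
- If $Z^*$ has the AP and the RNP, then $Z^*\hat\otimes W^*=(Z\hat\otimes_\varepsilon W)^*$ for every Banach space $W$. Here $\hat\otimes_\varepsilon$ is the injective tensor product.

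## 3. A vanishing lemma

A *$\mathbb Z$-module* is a Banach space with an invertible operator $\tau$ such that $\sup_{n\in\mathbb Z}\|\tau^n\|<\infty$. Equivalently, it is a unital Banach module over the convolution algebra $R=\ell_1(\mathbb Z)$. A *$\mathbb Z$-map* is an operator intertwining the operators $\tau$. A $\mathbb Z$-module is *dual* if it is a dual space and $\tau$ is an adjoint operator. On tensor products, $\tau$ always acts on the first factor only.

Fix a Borel probability measure $\mu$ on the unit circle $\mathbb T$, and let
$$F=L_1(\mu),\qquad(\tau f)(z)=zf(z).$$

Every $\mathbb Z$-module is a quotient of a module $\ell_1(\mathbb Z\times\Gamma)$, on which $\tau$ shifts the first coordinate: take $\Gamma$ to be the unit ball. We can therefore fix an exact sequence of $\mathbb Z$-modules
$$\cdots\xrightarrow{\partial}Q_1\xrightarrow{\partial}Q_0\xrightarrow{q}F\to0,\qquad Q_k=\ell_1(\mathbb Z\times\Gamma_k).$$
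It need not be admissible.

A $\mathbb Z$-map $Q_k\to Y$ is the same thing as a bounded family in $Y$ indexed by $\Gamma_k$. By the open mapping theorem, such maps lift through every surjective $\mathbb Z$-map. Hence the functors
$$\mathcal E^k(Y)=H^k\big(\operatorname{Hom}_{\mathbb Z}(Q_\bullet,Y)\big)\qquad(k\ge0)$$
take every short exact sequence of $\mathbb Z$-modules to a long exact sequence. Also $\mathcal E^0(Y)=\operatorname{Hom}_{\mathbb Z}(F,Y)$.

Call $Y$ *$F$-null* if $\mathcal E^k(Y)=0$ for all $k\ge0$. A retract of an $F$-null module is $F$-null.

**Lemma 1.** *If $Y=Z^*$ is a dual $\mathbb Z$-module, then $\mathcal E^k(Y)=0$ for all $k\ge1$.*

*Proof.* The exact sequence
$$0\to F^*\to Q_0^*\to Q_1^*\to\cdots$$
consists of injective Banach spaces, so it splits linearly. Indeed, by induction each kernel is injective, hence complemented, and the next kernel is isomorphic to a complement.

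Let $c:Q_k\to Y$ be a $\mathbb Z$-map with $c\partial=0$. Apply $\mathcal B(Z,\cdot)$ to the split sequence and identify $\mathcal B(Z,Q_i^*)$ with $\mathcal B(Q_i,Y)$. This gives an operator $b:Q_{k-1}\to Y$ with $b\partial=c$. The operators
$$b_N=\frac1N\sum_{n=1}^N\tau^{-n}b\tau^n$$
are uniformly bounded and satisfy $b_N\partial=c$ and $\|\tau b_N-b_N\tau\|\to0$. Let $b'$ be a cluster point in the topology of pointwise weak\* convergence. Since $\tau$ is weak\* continuous on $Y$, the operator $b'$ is a $\mathbb Z$-map, and $b'\partial=c$. ∎

**Lemma 2.** *Let $L$ be a dual $\mathbb Z$-module with the AP and the RNP, and suppose that $\operatorname{Hom}_{\mathbb Z}(F,L)=0$. Then $L\hat\otimes W$ is $F$-null for every Banach space $W$.*

*Proof.* We show that $\mathcal E^k(L\hat\otimes W)=0$ by induction on $k$, for all $W$ at once. The case $k=0$ holds because the $\mathbb Z$-maps $\mathrm{id}\otimes\psi:L\hat\otimes W\to L$ separate points.

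Let $k\ge1$ and put $W'=W^{**}/W$. We claim that
$$0\to L\hat\otimes W\to L\hat\otimes W^{**}\to L\hat\otimes W'\to0$$
is exact. The first map is isometric, since bounded bilinear forms on $L\times W$ extend to $L\times W^{**}$ with the same norm. The second is surjective, since $\hat\otimes$ preserves quotient maps. A bounded bilinear form on $L\times W^{**}$ which vanishes on $L\times W$ factors through $L\times W'$, so the Hahn–Banach theorem gives exactness in the middle.

We therefore have an exact sequence
$$\mathcal E^{k-1}(L\hat\otimes W')\to\mathcal E^k(L\hat\otimes W)\to\mathcal E^k(L\hat\otimes W^{**}).$$
The left term vanishes by the inductive hypothesis. If $L=Z^*$, then $L\hat\otimes W^{**}=(Z\hat\otimes_\varepsilon W^*)^*$ is a dual $\mathbb Z$-module. So the right term vanishes by Lemma 1. ∎

## 4. A criterion for infinite projective dimension

Let $V$ be a $\mathbb Z$-module, and make $V^*$ an $R$-module by means of $\tau^*$. Then $V\hat\otimes_RV^*$ is the quotient of $V\hat\otimes V^*$ by the closed span of the elements $\tau v\otimes\varphi-v\otimes\tau^*\varphi$. It is a $\mathbb Z$-module, and it carries the bounded functional $\operatorname{tr}(v\otimes\varphi)=\varphi(v)$.

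**Proposition 3.** *Let $A$ and $u$ be as in Theorem B, and let $F=L_1(\mu)$ be as in Section 3. Let $L$ be a right Banach $A$-module which is also a $\mathbb Z$-module, with $\tau$ commuting with the action of $A$. Let $V$ be a $\mathbb Z$-module. Assume the following.*

*(1) There are operators $\alpha:V\to L$ and $\gamma:L\to V$ such that, for all $v\in V$ and $x\in L$,*
$$\gamma\alpha=\mathrm{id}_V,\qquad\alpha(\tau v)=\tau\alpha(v)=\alpha(v)u,\qquad\gamma(xu)=\tau\gamma(x).$$

*(2) $L\hat\otimes W$ is $F$-null for every Banach space $W$.*

*(3) There is a $\mathbb Z$-map $\eta:F\to V\hat\otimes_RV^*$ with $\operatorname{tr}\circ\,\eta\ne0$.*

*Then $\operatorname{dh}_AL^*=\infty$.*

*Proof.* For a Banach algebra $S$, a right module $M$ and a left module $M'$, let $C_n(M,S,M')=M\hat\otimes S^{\hat\otimes n}\hat\otimes M'$, with the bar differential
$$\begin{aligned}d(x\otimes a_1\otimes\cdots\otimes a_n\otimes y)={}&xa_1\otimes a_2\otimes\cdots\otimes a_n\otimes y\\&+\sum_{i=1}^{n-1}(-1)^ix\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes y\\&+(-1)^nx\otimes a_1\otimes\cdots\otimes a_{n-1}\otimes a_ny.\end{aligned}$$
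Both $C_\bullet(V,R,V^*)$ and $C_\bullet(L,A_+,L^*)$ are complexes of $\mathbb Z$-modules.

Suppose, for a contradiction, that $L^*$ has an admissible projective resolution
$$0\to P_m\to\cdots\to P_0\xrightarrow{\pi}L^*\to0.$$
Put $N_k=L\hat\otimes_AP_k$, with $N_k=0$ for $k>m$, and write $d$ for the induced differential. Each $N_k$ is a $\mathbb Z$-module retract of some $L\hat\otimes W$, so it is $F$-null by (2). The functional
$$\varepsilon:N_0\to\mathbb C,\qquad\varepsilon(x\otimes p)=(\pi p)(x),$$
satisfies $\varepsilon d=0$. We now construct three chain maps of $\mathbb Z$-modules.

*First map.* The dual of $C_\bullet(V,R,V^*)$ is the Hochschild cochain complex of $R$ with coefficients in the dual bimodule $(V\hat\otimes V^*)^*$. Since $R$ is amenable, its cohomology vanishes in positive degrees [Jo]. In degree zero its cohomology is $(V\hat\otimes_RV^*)^*$. A complex of Banach spaces whose dual is exact is itself exact, by the closed range and Hahn–Banach theorems. Thus
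$$C_\bullet(V,R,V^*)\to V\hat\otimes_RV^*\to0$$
is exact. The lifting property of the $Q_k$ gives a chain map $Q_\bullet\to C_\bullet(V,R,V^*)$ covering $\eta$.

*Second map.* Let $\iota:R\to A_+$ be the bounded homomorphism with $\iota(\delta_n)=u^n$. By (1), for $a\in R$ we have
$$\alpha(va)=\alpha(v)\iota(a),\qquad\gamma^*(a\varphi)=\iota(a)\gamma^*(\varphi),$$
and $\alpha$ is a $\mathbb Z$-map. So the maps $\alpha\otimes\iota^{\otimes n}\otimes\gamma^*$ form a chain map $C_\bullet(V,R,V^*)\to C_\bullet(L,A_+,L^*)$ of $\mathbb Z$-modules.

*Third map.* There is a chain map of $A$-modules from the bar resolution $C_\bullet(A_+,A_+,L^*)$ to $P_\bullet$ covering the identity of $L^*$. Applying $L\hat\otimes_A(\cdot)$ gives a chain map $C_\bullet(L,A_+,L^*)\to N_\bullet$. It commutes with $\tau$, which acts only on $L$.

Let $f:Q_\bullet\to N_\bullet$ be the composite of the three maps. In degree zero, the second and third maps followed by $\varepsilon$ send $v\otimes\varphi$ to $(\gamma^*\varphi)(\alpha v)=\varphi(v)$. Since $q$ is surjective, (3) gives
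$$\varepsilon f_0=\operatorname{tr}\circ\,\eta\circ q\ne0.\tag{4.1}$$

On the other hand, $f$ is null-homotopic. To see this, we construct $\mathbb Z$-maps $h_k:Q_k\to N_{k+1}$ by downward induction so that
$$f_k=dh_k+h_{k-1}\partial\qquad(k\ge1).\tag{4.2}$$
Put $h_k=0$ for $k\ge m$. Then (4.2) holds for $k>m$. If it holds for $k+1$, then
$$(f_k-dh_k)\partial=d(f_{k+1}-h_k\partial)=d\,d\,h_{k+1}=0.$$
For $k\ge1$, the vanishing of $\mathcal E^k(N_k)$ now supplies $h_{k-1}$. For $k=0$, the vanishing of $\mathcal E^0(N_0)$ gives $f_0=dh_0$. Hence $\varepsilon f_0=0$, contradicting (4.1). ∎

## 5. Proof of Theorem B in case (a)

Put $c=\sup_{n\in\mathbb Z}\|U^n\|$. The spectrum $\sigma(U)$ is an uncountable compact subset of $\mathbb T$, so it carries a non-atomic probability measure $\mu$. We take $F=L_1(\mu)$ and $V=L_2(\mu)$, with $\tau$ acting on both as multiplication by $z$.

By the strong law of large numbers and the separability of $C(\mathbb T)$, there are points $z_n\in\sigma(U)$ such that
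$$\frac1N\sum_{n=1}^Ng(z_n)\to\int g\,d\mu\qquad(g\in C(\mathbb T)).\tag{5.1}$$

**The module $L$.** For a Banach space $G$, let $\Lambda(G)$ be the Hausdorff completion of $\ell_\infty(\mathbb N;G)$ for the seminorm
$$|x|=\lim_{N\to\mathcal U}\Big(\frac1N\sum_{n=1}^N\|x_n\|^2\Big)^{1/2}.$$
Norm-null sequences have seminorm zero. A bounded sequence of operators $G\to G'$ induces an operator $\Lambda(G)\to\Lambda(G')$. If $G$ is a Hilbert space, then so is $\Lambda(G)$.

Let $L=\Lambda(E)$, with the commuting actions
$$(x_n)a=(x_na),\qquad\tau(x_n)=(z_nx_n).$$

**Condition (1).** Put $D_n=\frac1n\sum_{k=0}^{n-1}z_n^{-k}U^k$. Then $\|D_n\|\le c$ and $\|D_n(U-z_n)\|\le2c/n$. Also $D_n-I$ is a polynomial in $U$ times $U-z_n$.

Being a boundary point of $\sigma(U)$, the point $z_n$ is an approximate eigenvalue. So there is a unit vector $e_n$ with
$$\|Ue_n-z_ne_n\|<1/n,\qquad\|D_ne_n-e_n\|<1/n.$$
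Choose $\psi_n\in E^*$ with $\|\psi_n\|=\psi_n(e_n)=1$, and put $e_n^*=\psi_nD_n$. Then
$$\|e_n^*\|\le c,\qquad e_n^*(e_n)\to1,\qquad\|e_n^*U-z_ne_n^*\|\to0.$$

By (5.1), the map $g\mapsto(g(z_n)e_n)_n$ on $C(\mathbb T)$ induces an isometry $\alpha:L_2(\mu)\to L$. For $x\in\ell_\infty(\mathbb N;E)$, define $\gamma(x)\in L_2(\mu)$ by
$$\int\gamma(x)\,g\,d\mu=\lim_{N\to\mathcal U}\frac1N\sum_{n=1}^Ng(z_n)e_n^*(x_n)\qquad(g\in C(\mathbb T)).$$
By the Cauchy–Schwarz inequality and (5.1), the right side has modulus at most $c\|g\|_{L_2(\mu)}|x|$. So $\gamma$ is well defined and extends to an operator $L\to V$.

The identity $\alpha\tau=\tau\alpha$ is immediate. The other identities in (1) are checked on the dense subspaces just used:

- $\gamma\alpha=\mathrm{id}$ follows from $e_n^*(e_n)\to1$ and (5.1);
- $\alpha(v)u=\tau\alpha(v)$ follows from $\|Ue_n-z_ne_n\|\to0$;
- $\gamma(xu)=\tau\gamma(x)$ follows from $\|e_n^*U-z_ne_n^*\|\to0$.

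**Condition (2).** We check the hypotheses of Lemma 2.

*$L$ is reflexive.* The map
$$x\mapsto\big(N^{-1/2}(x_1,\dots,x_N,0,\dots)\big)_N$$
embeds $L$ isometrically in the ultrapower $\ell_2(E)_{\mathcal U}$. This ultrapower is reflexive, because $\ell_2(E)$ is superreflexive whenever $E$ is. In particular, $L$ is a dual $\mathbb Z$-module with the RNP.

*$L$ has the AP.* Let $K\subset L$ be compact and let $\delta>0$. Choose $x^1,\dots,x^k\in\ell_\infty(\mathbb N;E)$ such that every point of $K$ is within $\delta$ of one of their classes. By the UAP, there are operators $S_n$ on $E$, of norm at most $\lambda$ and rank at most $m=m(k)$, which fix $x^1_n,\dots,x^k_n$. The induced operator $S$ on $L$ satisfies $|Sx-x|\le(\lambda+1)\delta$ for $x\in K$.

Using Auerbach bases of their ranges, factor the $S_n$ through $\ell_2^m$ with factors bounded independently of $n$. Then $S$ factors through the Hilbert space $\Lambda(\ell_2^m)$. Since Hilbert spaces have the AP, some finite-rank operator is within $\delta$ of $S$ on $K$. As $\delta$ is arbitrary, $L$ has the AP.

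*$\operatorname{Hom}_{\mathbb Z}(F,L)=0$.* Since $\mu$ is non-atomic, Wiener's lemma gives $\frac1N\sum_{n=1}^N\big|\int z^n\,d\mu\big|^2\to0$. Hence there are integers $n_k$ with
$$\sum_{|l|\le k}\Big|\int z^{n_k+l}\,d\mu\Big|^2<\frac1k.$$
Trigonometric polynomials are dense in $L_1(\mu)$, so $\int z^{n_k}h\,d\mu\to0$ for every $h\in L_1(\mu)$. It follows that $z^{n_k}g\to0$ weakly in $L_1(\mu)$ for every $g\in L_1(\mu)$.

Let $T:F\to L$ be a $\mathbb Z$-map. It is weakly compact, and $L_1(\mu)$ has the Dunford–Pettis property, so $|T(z^{n_k}g)|\to0$. But $|T(z^{n_k}g)|=|\tau^{n_k}Tg|=|Tg|$. Thus $T=0$.

**Condition (3).** Identify $V^*$ with $L_2(\mu)$ by the bilinear pairing $\int gh\,d\mu$. The dual of $V\hat\otimes_RV^*$ is the commutant of multiplication by $z$ on $L_2(\mu)$, which is $L_\infty(\mu)$. So the product map
$$V\hat\otimes_RV^*\to L_1(\mu),\qquad g\otimes h\mapsto gh,$$
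has bijective adjoint, and is an isomorphism of $\mathbb Z$-modules. Its inverse $\eta$ satisfies $\operatorname{tr}\eta(1)=1$.

Proposition 3 now gives $\operatorname{dh}_AL^*=\infty$. ∎

## 6. Proof of Theorem B in case (b)

We may assume that $E$ is an $L_1$-space: add a complementary summand on which $A$ acts as zero, and extend $r$ by zero.

Let $\mu$ be the point mass at $1$, so that $F=\mathbb C$ with $\tau=\mathrm{id}$. Let $V=\ell_1(\mathbb Z)$ with $\tau=s$.

On $\ell_1(\mathbb Z;E)=\ell_1(\mathbb Z)\hat\otimes E$, let $A$ act on the second factor and let $\tau=s\otimes\mathrm{id}$. These commuting actions pass to the ultrapower
$$M=\ell_1(\mathbb Z;E)_{\mathcal U}.$$
This is again an $L_1$-space [Hei], and $\tau$ is an isometric lattice automorphism of it. Put
$$M_c=\bigcap\{\ker T:T\in\operatorname{Hom}_{\mathbb Z}(M,V)\}.$$
Every operator commuting with $\tau$ leaves $M_c$ invariant. So $L=M/M_c$ is a right $A$-module with a commuting $\mathbb Z$-action. The next lemma is a form of the Hopf decomposition from ergodic theory.

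**Lemma 4.** *There is a Banach space $G$ such that $L\cong\ell_1(\mathbb Z)\hat\otimes G$ as $\mathbb Z$-modules.*

*Proof.* The dual $M^*$ is a commutative von Neumann algebra acting on $M$ by multiplication. The map $\theta=(\tau^{-1})^*$ is an automorphism of this algebra, and $\tau(pM)=\theta(p)M$ for every projection $p\in M^*$.

Call a projection $p$ *wandering* if $p\,\theta^n(p)=0$ for all $n\ne0$. The supremum of a chain of wandering projections is wandering, so there is a maximal wandering projection $p$. Put $e=\sum_{n\in\mathbb Z}\theta^n(p)$. Then $\theta(e)=e$, and $eM$ is the $\ell_1$-sum of the spaces $\tau^n(pM)$. Hence, as $\mathbb Z$-modules,
$$M/(1-e)M\cong eM\cong\ell_1(\mathbb Z)\hat\otimes pM.$$
It remains to show that $M_c=(1-e)M$. The $\mathbb Z$-maps $\mathrm{id}\otimes\psi$ into $V$ separate the points of $\ell_1(\mathbb Z)\hat\otimes pM$, so $M_c\subseteq(1-e)M$.

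Conversely, let $T:M\to V$ be a $\mathbb Z$-map, and define $\varphi\in M^*$ by $\varphi(x)=(Tx)(0)$. Then $(Tx)(n)=\theta^n(\varphi)(x)$. Thus $\|\sum_{n\in J}c_n\theta^n(\varphi)\|\le\|T\|$ for all finite $J\subset\mathbb Z$ and unimodular scalars $c_n$. Evaluating at each character of $M^*$ and choosing the $c_n$ suitably gives
$$\sum_{n\in J}\theta^n(|\varphi|)\le\|T\|\,1.\tag{6.1}$$

Suppose that $(1-e)\varphi\ne0$. Then there are $\delta>0$ and a non-zero projection $p_1\le1-e$ with $\delta p_1\le|\varphi|$. By (6.1), the product $\prod_{n\in J}\theta^n(p_1)$ vanishes whenever $|J|>\|T\|/\delta$. Choose a non-empty finite set $J$ of largest cardinality such that
$$p_2=\prod_{n\in J}\theta^n(p_1)\ne0.$$
For $k\ne0$, the set $J\cup(J+k)$ is strictly larger than $J$, so $p_2\,\theta^k(p_2)=0$. Since $p_2\le1-e$, the projection $p+p_2$ is wandering. This contradicts the maximality of $p$.

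Hence $\varphi$ vanishes on $(1-e)M$. So does every $\theta^n(\varphi)$, and therefore so does $T$. ∎

**Condition (1).** Define $\gamma_0:\ell_1(\mathbb Z;E)\to V$ and $\alpha_N:V\to\ell_1(\mathbb Z;E)$ by
$$\gamma_0\Big(\sum_k\delta_k\otimes x_k\Big)=\sum_ks^krx_k,\qquad\alpha_N(v)=\frac1N\sum_{k=1}^N\delta_k\otimes js^{-k}v.$$
Then $\|\gamma_0\|\le\|r\|$ and $\|\alpha_N\|\le\|j\|$. The identities $rj=\mathrm{id}$, $rU=sr$ and $Uj=js$ give
$$\gamma_0\alpha_N=\mathrm{id},\qquad\gamma_0(xu)=s\gamma_0(x)=\gamma_0(\tau x),\qquad\alpha_N(v)u=\alpha_N(sv).$$
The sums defining $\tau\alpha_N(v)$ and $\alpha_N(sv)$ differ only in their two end terms, so $\|\tau\alpha_N-\alpha_Ns\|\le2\|j\|/N$.

Let $\alpha(v)\in L$ be the class of $(\alpha_N(v))_N$. On $M$, define
$$\gamma\big((x^N)_N\big)=\text{weak*-}\lim_{N\to\mathcal U}\gamma_0(x^N)\in\ell_1(\mathbb Z)=c_0(\mathbb Z)^*.$$
Since $s$ is weak\* continuous, $\gamma$ is a $\mathbb Z$-map and $\gamma(xu)=s\gamma(x)$. In particular, $\gamma$ vanishes on $M_c$ and descends to $L$. The remaining identities in (1) follow from those for $\alpha_N$ and $\gamma_0$.

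**Condition (2).** The dual $\mathbb Z$-module $\ell_1(\mathbb Z)$ has the AP and the RNP. It has no non-zero invariant vector, so $\operatorname{Hom}_{\mathbb Z}(F,\ell_1(\mathbb Z))=0$. By Lemmas 4 and 2, the module $L\hat\otimes W\cong\ell_1(\mathbb Z)\hat\otimes(G\hat\otimes W)$ is $F$-null.

**Condition (3).** Let $\mathbf 1\in V^*=\ell_\infty(\mathbb Z)$ be the constant sequence. Since $s^*\mathbf 1=\mathbf 1$, the element $\delta_0\otimes\mathbf 1$ of $V\hat\otimes_RV^*$ is $\tau$-invariant. It has trace $1$, so we may take $\eta(1)=\delta_0\otimes\mathbf 1$.

Proposition 3 again gives $\operatorname{dh}_AL^*=\infty$. This completes the proof of Theorem B. ∎

## 7. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Suppose that $T\in\mathcal B(E)$ is invertible and $\sup_{n\in\mathbb Z}\|T^n\|<\infty$. Then $u=1+(T-I_E)\in\mathcal B(E)_+$ is invertible, and its powers $u^n=1+(T^n-I_E)$ are bounded. The space $E^*$ is a right $\mathcal B(E)$-module on which $u$ acts as $T^*$. The spaces $E$ and $E^{**}$ are right $\mathcal B(E)^{\rm op}$-modules on which $u$ acts as $T$ and $T^{**}$. We choose $T$ in each case.

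(i) Let $T$ be diagonal with respect to the unconditional basis of the complemented subspace, with diagonal entries forming a dense subset of $\mathbb T$. Let $T$ be the identity on a complement. Its positive and negative powers are uniformly bounded, and $\sigma(T)=\sigma(T^*)=\mathbb T$. Superreflexivity and the UAP pass from $E$ to $E^*$ [Hei]. So Theorem B(a) applies to both $E^*$ and $E$, giving $\operatorname{dg}\mathcal B(E)=\operatorname{dg}\mathcal B(E)^{\rm op}=\infty$.

For the other two cases we use the following classical facts [LP, LR]. An infinite-dimensional $\mathcal L_1$-space contains a complemented copy of $\ell_1$. The dual of an $\mathcal L_\infty$-space is an $\mathcal L_1$-space. The dual of an $\mathcal L_1$-space is injective, so its bidual is isomorphic to a complemented subspace of an $L_1$-space $\ell_\infty(\Gamma)^*$. Note also that the canonical inclusion and projection between $\ell_1(\mathbb Z)$ and $\ell_1(\mathbb Z)^{**}$ intertwine $s$ and $s^{**}$.

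(ii) Write $E\cong\ell_1(\mathbb Z)\oplus E'$ and let $T=s\oplus I$. Theorem B(b) applies to $E^{**}$ and gives $\operatorname{dg}\mathcal B(E)^{\rm op}=\infty$.

(iii) Write $E\cong G\oplus E'$, where $G$ is $c_0(\mathbb Z)$ or $\ell_\infty(\mathbb Z)$, and let $T=s^*|_G\oplus I$. Then $T^*$ has $s$ or $s^{**}$ as a direct summand. The $\mathcal L_1$-space $E^*$ is complemented in its bidual, so it is isomorphic to a complemented subspace of an $L_1$-space. Theorem B(b) applies to $E^*$ and gives $\operatorname{dg}\mathcal B(E)=\infty$.

In every case, a left or right module has infinite projective dimension. So for each $n\ge1$ there is a Banach bimodule $Y_n$ with $\mathcal H^n(\mathcal B(E),Y_n)\ne0$. Renorm the $Y_n$ to make the actions contractive, and let $Y$ be their $\ell_1$-sum. Each $Y_n$ is a bimodule retract of $Y$, so $\mathcal H^n(\mathcal B(E),Y)\ne0$ for all $n\ge1$. ∎

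**Proof of Corollary C.** Represent $A$ faithfully on a Hilbert space $H$, and let $a=a^*\in A$ have uncountable spectrum. The element $u=e^{ia}\in A_+$ satisfies $\|u^n-1\|\le2$ for all $n\in\mathbb Z$. Since $t\mapsto e^{it}$ is countable-to-one, $u$ acts on the right module $H^*$ with uncountable spectrum. Apply Theorem B(a).

For $A=\ell_1(\mathbb Z)$, apply Theorem B(b) with $E=A$ and $u=1+\delta_1-\delta_0$. ∎

## 8. Proof of Theorem D

By [MP, Theorem 1.2], there are a Banach space $E$ with a Schauder basis and projections $I_k\in\mathcal B(E)$, $k\in\mathbb N$, with the following properties:

- $I_kI_l=0$ for $k\ne l$;
- $(I_k)$ is equivalent to the unit vector basis of $\ell_2$;
- $\mathcal B(E)=\mathcal K(E)\oplus\overline{\operatorname{span}}\{I_k:k\in\mathbb N\}\oplus\mathbb CI$, where $\mathcal K(E)$ is the ideal of compact operators.

Following the pullback strategy of [LS], we transfer to $\mathcal B(E)$ Feldman's classical extension [Fe] of the algebra $\ell_2$ with the pointwise product.

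Write each $T\in\mathcal B(E)$ as a compact operator plus $\sum_kx_k(T)I_k+\chi(T)I$. Then $\chi$ is a character, the map $x=(x_k):\mathcal B(E)\to\ell_2$ is bounded and linear, and
$$x(ST)=x(S)x(T)+\chi(S)x(T)+\chi(T)x(S).\tag{8.1}$$
Make $\mathbb C$ a bimodule through $\chi$. For a linear functional $\Omega$ on $\mathcal B(E)$, not necessarily bounded, put
$$\delta\Omega(S,T)=\chi(S)\Omega(T)-\Omega(ST)+\Omega(S)\chi(T).$$

The bilinear form $\Upsilon(S,T)=\sum_kx_k(S)x_k(T)$ is bounded. Extend the summation functional on $\ell_1$ to a linear functional $\omega$ on $\ell_2$. By (8.1),
$$\Upsilon=\delta(-\omega\circ x).\tag{8.2}$$
In particular, $\Upsilon$ is a bounded $2$-cocycle. So $\mathcal B(E)\oplus\mathbb C$, with the product
$$(S,\xi)(T,\zeta)=\big(ST,\ \chi(S)\zeta+\xi\chi(T)+\Upsilon(S,T)\big),$$
is a unital Banach algebra under an equivalent norm. The first coordinate projection makes it a singular, admissible extension of $\mathcal B(E)$ with one-dimensional kernel.

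Every linear right inverse of this projection has the form $T\mapsto(T,-\Omega(T))$, and it is multiplicative exactly when $\delta\Omega=\Upsilon$. By (8.2), the extension splits algebraically.

On the other hand, $\delta\Omega=\Upsilon$ forces $-\Omega(I_k)=\Upsilon(I_k,I_k)=1$ for every $k$. Hence
$$|\Omega(I_1+\dots+I_n)|=n,\qquad\text{while}\qquad\|I_1+\dots+I_n\|=O(\sqrt n).$$
So $\Omega$ is unbounded, and the extension does not split strongly. ∎
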